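\documentclass[reqno,12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The Morse index and the distance to stability]
{The Morse index and the distance to stability for Schr\"odinger systems}
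\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For Schr\"odinger operators with indefinite $n\times n$ matrix potentials, we
prove a converse to the Cwikel--Lieb--Rozenblum and Lieb--Thirring
inequalities, with constants independent of $n$. An operator of Morse index
$N$ in dimension $d$ can be made nonnegative by adding a matrix potential
$W\ge0$ with $\int\tr W^{d/2}\le C_dN$, and the same $W$ obeys the
corresponding bound for every moment of the negative eigenvalues. For $d\ge3$
the Morse index is therefore equivalent to a power of the distance from the
potential to the set of stable potentials, up to an arbitrarily small change in
the coefficient of the Laplacian.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

We study the system
\begin{equation}\label{problem}
\begin{aligned}
Hu:=-\Delta u+V(x)u&=\lambda u &&\text{in }\Omega,\\
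u&=0&&\text{on }\partial\Omega,
\end{aligned}
\end{equation}
where $\Omega\subset\R^d$ is an arbitrary open set, $u$ takes values in $\F^n$
with $\F=\R$ or $\C$, and $V$ is a locally integrable, self-adjoint $n\times n$
matrix. The negative part of $V$ is assumed to be form bounded by $-\Delta$
with relative bound less than one. Then $H$ is defined by the closed form
\begin{equation}\label{form}
q(u)=\int_\Omega\big(|\nabla u|^2+\langle Vu,u\rangle\big)\,dx,\qquad
u\in H^1_0(\Omega;\F^n),\quad V_+^{1/2}u\in L^2 .
\end{equation}
We write $N(H,\mu)$ for the dimension of the spectral subspace of $H$ for
$(-\infty,\mu)$, so that $\Mor(H)=N(H,0)$ is the Morse index. For $\gamma>0$ we
let $\Tr H_-^\gamma$ be the sum of $|\lambda|^\gamma$ over the negative
eigenvalues, with value $\infty$ if there is negative essential spectrum, and
we set $\Tr H_-^0=\Mor(H)$. The trace of an $n\times n$ matrix is denoted by
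$\tr$.

Our aim is to find a quantity that measures $\Mor(H)$ from both sides, for
every $V$ and uniformly in the number $n$ of components. On an interval the
Morse index is a count of conjugate points with multiplicity, expressed by the
Maslov index \cite{Arnold}; Howard and Sukhtayev \cite{HS} give this formula for
all separated self-adjoint boundary conditions. Exact formulas persist in
higher dimensions \cite{DJ,CJLS}, but they involve infinite-dimensional spaces
of Cauchy data, and do not directly say how large the index is.

The basic estimates of its size are the Cwikel--Lieb--Rozenblum ($\gamma=0$)
and Lieb--Thirring ($\gamma>0$) inequalities. For a matrix potential $W\ge0$ on
$\R^d$ they state that
\begin{equation}\label{LT}
\Tr(-\Delta-W)_-^\gamma\le L_{\gamma,d}\int_{\R^d}\tr W^{\gamma+d/2}\,dx,
\end{equation}
with $L_{\gamma,d}$ independent of $n$, provided that
\begin{equation}\label{range}
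\gamma\ge\tfrac12\ \ (d=1),\qquad\gamma>0\ \ (d=2),\qquad\gamma\ge0\ \ (d\ge3).
\end{equation}
See \cite{LT,HLW,Hun} and Section \ref{upper}. Applied with $W=V_-$, this bound
can be far from the truth. Its right side can be infinite while $H\ge0$,
as happens for Hardy potentials and for rapidly oscillating ones.

Lower bounds have a long history in the scalar case. For $V\le0$ there are the
estimates by cubes of Fefferman \cite{Fef} and of Kerman and Sawyer \cite{KS},
and the conformal bounds of Korevaar \cite{Kor} and of Grigor'yan, Netrusov and
Yau \cite{GNY}. Grigor'yan, Nadirashvili and Sire \cite{GNS} extended the latter
to signed potentials, as conjectured in \cite{GNY}. Damanik and Remling
\cite{DR} for $d=1$, and Safronov \cite{Saf} and Killip, Molchanov and Safronov
\cite{KMS} in higher dimensions, estimate the potential in terms of the negative
eigenvalues. Two-sided bounds through the landscape function are proved in
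\cite{DFM,BFS}, under doubling or Harnack conditions. For systems, there is a
reverse Lieb--Thirring inequality when $d=1$ and $\gamma=\frac12$; see
\cite{Weder}. The scalar arguments rest on positive solutions or on packings by
disjoint sets. Systems have no positive solutions, and a packing does not
record how many of the $n$ directions are unstable at a given place.

We will show that \eqref{LT} can be reversed once $V_-$ is replaced by the
smallest potential that stabilizes $H$.

\begin{definition}\label{distance}
For $p>0$ let
\[
\cD_p(H):=\inf\int_\Omega\tr W^p\,dx,
\]
where the infimum is over measurable matrix potentials $W\ge0$ such that
$H+W\ge0$, that is, $q(u)+\int\langle Wu,u\rangle\ge0$ for all $u\in\dom q$.
\end{definition}

For $p\ge1$, the number $\cD_p(H)^{1/p}$ is the $L^p$ distance from $V$ to the
convex set of stable potentials. The construction of a good $W$ uses very
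little about \eqref{problem}, and the applications need some extra generality.
Let $M$ be a complete connected Riemannian manifold of dimension $d$, and
suppose there are constants $D\ge1$ and $v$ such that for every $r>0$:
\begin{itemize}
\item[(G1)] a set whose points are at mutual distances at least $r$ has at most
$D$ points in any ball of radius $4r$;
\item[(G2)] every ball of radius $r$ has volume at most $vr^d$.
\end{itemize}
These conditions hold on $\R^d$, with $D$ and $v$ depending only on $d$, and on
every closed manifold.

\begin{definition}\label{local}
Let $\Omega\subset M$ be open. A densely defined closed form $q$ in
$L^2(\Omega;\F^n)$, bounded from below, is \emph{local} if for every bounded
Lipschitz function $\chi:M\to\R$ and every $u\in\dom q$ we have
$\chi u\in\dom q$ and
\begin{equation}\label{locality}
\big|q(\chi u)-\Re q(u,\chi^2u)\big|\le\int_\Omega|\nabla\chi|^2|u|^2\,dx .
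\end{equation}
The self-adjoint operator associated with such a form is also called local.
\end{definition}

The form \eqref{form} is local, because
$|\nabla(\chi u)|^2-\Re\langle\nabla u,\nabla(\chi^2u)\rangle
=|\nabla\chi|^2|u|^2$ and the potential cancels. Boundary terms cancel in the
same way, so Neumann and Robin problems and all the operators of \cite{HS} are
local. The identity also holds when $\nabla$ is a metric connection on a vector
bundle, which can be trivialized measurably.

Our main theorem is the following.

\begin{theorem}\label{main}
Assume {\rm(G1)} and {\rm(G2)}. Let $H$ be a local operator with
$N(H,\mu)<\infty$ for all $\mu<0$. Then there is a bounded measurable matrix
potential $W\ge0$ such that $H+W\ge0$ and, for every $\gamma\ge0$,
\begin{equation}\label{converse}
\int_\Omega\tr W^{\gamma+d/2}\,dx\le C_\gamma\,\Tr H_-^\gamma .
\end{equation}
The constant $C_\gamma$ depends only on $\gamma$, $d$, $D$ and $v$. In
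particular, it is independent of $n$, $\Omega$ and $H$. If $\Mor(H)<\infty$,
then $W$ has the form
\begin{equation}\label{bumps}
W(x)=128D\sum_{j=1}^JR_j^{-2}\,e_j(x)e_j(x)^*,\qquad J\le3\Mor(H),
\end{equation}
where $e_j$ is a measurable vector field with $|e_j|\le1$ that vanishes outside
a ball of radius $R_j$.
\end{theorem}

Each term of \eqref{bumps} has a location, a length scale, and a single
direction at each point. These terms are a higher-dimensional substitute for
conjugate points counted with multiplicity. Together with \eqref{LT}, the
theorem gives a two-sided estimate.

\begin{theorem}\label{twosided}
Let $H$ be as in \eqref{problem}, let $\gamma$ satisfy \eqref{range}, and for
$\varepsilon>0$ put $H_\varepsilon=-(1+\varepsilon)\Delta+V$. Then
\begin{equation}\label{both}
L_{\gamma,d}^{-1}\,\varepsilon^{d/2}\,\Tr(H_\varepsilon)_-^\gamma
\le\cD_{\gamma+d/2}(H)\le C_\gamma\,\Tr H_-^\gamma ,
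\end{equation}
with constants depending only on $\gamma$ and $d$. In particular, for $d\ge3$,
\[
L_{0,d}^{-1}\,\varepsilon^{d/2}\Mor(H_\varepsilon)\le\cD_{d/2}(H)\le C_0\Mor(H).
\]
\end{theorem}

\begin{remark}
The passage from $H$ to $H_\varepsilon$ cannot be avoided, and the power
$\varepsilon^{d/2}$ is optimal; see Example 1 in Section \ref{s4}. The constants
$C_\gamma$ that we obtain are explicit but are not sharp.
\end{remark}

\begin{remark}
The uniformity in $n$ is the heart of the matter. It fails for scalar
stabilizers $W=wI$: if $V$ acts on only one component, such a $W$ loses a factor
$n$ in \eqref{converse}. For $n=1$ and $\gamma=0$ on a closed manifold, the
existence of a stabilizer satisfying \eqref{converse} is closely related, by a
conformal change of metric and duality, to the theorem of \cite{GNS}. Our
argument is independent of that theorem, and Example 4 extends it to systems.
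\end{remark}

\begin{remark}
The proof works upward through the negative spectrum and treats the energy $-E$
on balls of radius comparable to $E^{-1/2}$. This use of natural length scales
appears in \cite{DR,Saf,KMS}, and the localization formula and the
Birman--Schwinger principle are standard \cite{CFKS}. The additional step is
to show that a ball carrying $m$ unstable directions can be stabilized by a
potential of pointwise rank at most $3m$, chosen so that the Morse index of the
\emph{whole} operator drops by $m$. The index then pays for each ball exactly
once, however many scales are present.
\end{remark}

Section \ref{s2} collects three lemmas on quadratic forms. Theorems \ref{main}
and \ref{twosided} are proved in Section \ref{s3}. Section \ref{s4} contains four
examples: the optimality of \eqref{both}, a convex variational formula, a
comparison theorem between a system and its scalar averages, and a matrix
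version of the bounds of \cite{Kor,GNY,GNS}.

\section{The Morse index of a local form}\label{s2}

If a self-adjoint operator $A$ is bounded from below and has form $a$, then
$N(A,\mu)$ is the supremum of the dimensions of the subspaces of $\dom a$ on
which $a-\mu\|\cdot\|^2$ is negative definite. We use this description
throughout. The orthogonal projection onto a closed subspace $Z$ is written
$P_Z$, and $B(y,r)$ is an open ball. We also put
\[
[s]:=\min\{1,\max\{s,0\}\},\qquad s\in\R .
\]
Adding a bounded self-adjoint matrix potential to a local operator does not
change the left side of \eqref{locality}, so the sum is again local.

\begin{lemma}\label{IMS}
Let $a$ be a local form.
\begin{itemize}
\item[(i)] Let $\chi_j$ be bounded Lipschitz functions with $\sum_j\chi_j^2=1$.
If $u\in\dom a$ and $\chi_ju=0$ for all but finitely many $j$, then
\[
\sum_ja(\chi_ju)\le a(u)+\int\sum_j|\nabla\chi_j|^2|u|^2\,dx .
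\]
\item[(ii)] If $u\in\dom a$ vanishes outside $B(y,2r)$ and $w\in\dom a$
vanishes in $B(y,3r)$, then $a(u+w)=a(u)+a(w)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), sum \eqref{locality} over $j$. For (ii), apply \eqref{locality} to
$u+w$ and $\chi=[3-\dist(\cdot,y)/r]$. We have $\chi(u+w)=\chi^2(u+w)=u$, and
$\nabla\chi=0$ almost everywhere on the set where $u+w\ne0$. Hence
$a(u)=\Re a(u+w,u)$, which says that $\Re a(w,u)=0$.
\end{proof}

By an \emph{$r$-net} we mean a maximal set $\{y_i\}\subset M$ of points at
mutual distances at least $r$. The balls $B(y_i,r)$ cover $M$. By (G1), each
point lies in at most $D$ of the balls $B(y_i,4r)$, and a bounded set meets only
finitely many of them.

\begin{lemma}\label{global}
Let $a$ be a local form, $\{y_i\}$ an $r$-net and $b\in\R$. Suppose that
$a(u)\ge-b\|u\|^2$ whenever $u\in\dom a$ vanishes outside one of the balls
$B(y_i,2r)$. Then $a(u)\ge-(b+Dr^{-2})\|u\|^2$ for all $u\in\dom a$.
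\end{lemma}

\begin{proof}
Put $\eta_i=[2-\dist(\cdot,y_i)/r]$ and $\chi_i=\eta_i/(\sum_j\eta_j^2)^{1/2}$.
Since $\sum_j\eta_j^2\ge1$, we have
$\sum_i|\nabla\chi_i|^2\le\sum_i|\nabla\eta_i|^2\le Dr^{-2}$. Lemma
\ref{IMS}(i) gives the claim when $u$ has bounded support.

For general $u$, fix $x_0\in M$ and let
$\theta=\frac\pi2[\dist(\cdot,x_0)/R-1]$. By Lemma \ref{IMS}(i),
\[
a(u)\ge a(u\cos\theta)+a(u\sin\theta)-(\pi/2R)^2\|u\|^2 .
\]
The function $u\cos\theta$ has bounded support. As $R\to\infty$ we have
$\|u\sin\theta\|\to0$, and $a$ is bounded from below, so the claim follows.
\end{proof}

The third lemma does not involve locality. It says that if a multiple of a
projection removes $m$ eigenvalues, then a part of it of rank at most $m$
already does so. We allow essential spectrum to begin at $\mu$.

\begin{lemma}\label{compress}
Let $A$ be self-adjoint and bounded from below, with $N(A,\mu)<\infty$. Let $K$
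be an orthogonal projection, let $t>0$, and suppose that
\[
N(A+tK,\mu)\le N(A,\mu)-m
\]
for an integer $m\ge0$. Then there is a subspace $Z\subset\ran K$ with
$\dim Z\le m$ and $N(A+tP_Z,\mu)\le N(A,\mu)-m$.
\end{lemma}

\begin{proof}
We may take $\mu=0$. Write $N=\Mor(A)$ and suppose first that $m=1$. Let
$\lambda(s)$ be the $N$th min--max value of $A+sK$. It is continuous in $s$, and
$\lambda(0)<0\le\lambda(t)$. Given $0<\tau<-\lambda(0)$, choose $s\in(0,t)$ with
$\lambda(s)=-\tau$. Since $A+sK\ge A$ has finite Morse index, $-\tau$ is an
eigenvalue, and there is $f\ne0$ with
\[
(A+\tau)f=-sKf .
\]
The operator $A$ has no spectrum in $(\lambda(0),0)$, so $Kf\ne0$. Set
$g_\tau=Kf/\|Kf\|$.

Let $b$ be the form of $A+\tau$, which has index $N$. We have
$b(f)=-s\|Kf\|^2<0$, and $b(f,w)=0$ if $w\perp Kf$. Thus $b$ has index at most
$N-1$ on the set of such $w$. Every $u\in\dom b$ can be written uniquely as
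$u=\alpha f+w$ with $w\perp Kf$, and then
\[
b(u)+t|\langle g_\tau,u\rangle|^2=b(w)+(t-s)|\alpha|^2\|Kf\|^2\ge b(w).
\]
It follows that the form on the left has index at most $N-1$.

Let $\tau\to0$ along a sequence for which $g_\tau$ converges weakly to some
$g\in\ran K$, $\|g\|\le1$. The forms above converge to
$a+t|\langle g,\cdot\rangle|^2$ uniformly on the unit sphere of any
finite-dimensional subspace of $\dom a$, so this form also has index at most
$N-1$. In particular $g\neq0$. Normalizing $g$ only increases the form, and so
the line $Z_1$ spanned by $g$ has the required property.

For $m>1$, put $A_1=A+tP_{Z_1}$ and $K_1=K-P_{Z_1}$. A perturbation of rank one
changes the index by at most one, so $\Mor(A_1)=N-1$. Since $A_1+tK_1=A+tK$, we
conclude by induction, applied to $A_1$, $K_1$ and $m-1$.
\end{proof}

\section{Stabilizing the Schr\"odinger operator}\label{s3}

We build $W$ in three stages: on one ball, on all balls of one radius, and at
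all radii. In the first two stages $E>0$ is fixed, and
\begin{equation}\label{radius}
r:=2\sqrt{D/E},\qquad\text{so that}\qquad
Dr^{-2}=\tfrac14E,\quad(\pi/2r)^2\le E .
\end{equation}

\subsection{One ball}

\begin{lemma}\label{ball}
Let $A$ be a local operator with $A\ge-E$ and $N(A,-E/4)<\infty$, and let
$y\in M$. There are an integer $m\ge0$ and a measurable field $\Pi(x)$ of
orthogonal projections in $\F^n$ with the following properties, where
$A'=A+2E\,\Pi$.
\begin{itemize}
\item[(a)] $\Pi(x)$ has rank at most $3m$, and it vanishes outside $B(y,4r)$.
\item[(b)] The form of $A'$ is bounded below by $-\frac14E\|u\|^2$ on functions
that vanish outside $B(y,2r)$.
\item[(c)] $N(A',-E/4)\le N(A,-E/4)-m$.
\item[(d)] If $\Mor(A)<\infty$, then $\Mor(A')\le\Mor(A)-m$.
\end{itemize}
\end{lemma}

\begin{proof}
{\em Step 1.} Let $a$ be the form of $A$, and let $X$ be the space of those
$u\in\dom a$ that vanish outside $B(y,2r)$. The restriction of $a$ to $X$ is a
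closed form in the $L^2$ closure of $X$. Let $Z_*\subset X$ be the spectral
subspace of the associated operator for $(-\infty,-E/4)$, and put $m=\dim Z_*$.
Then $m\le N(A,-E/4)<\infty$. Since $a\ge-E$, the spectral theorem gives
\begin{equation}\label{inside}
a(u)+2E\|P_{Z_*}u\|^2\ge-\tfrac14E\|u\|^2,\qquad u\in X .
\end{equation}

{\em Step 2.} Let $K$ be multiplication by the indicator function of $B(y,4r)$.
Take $\mu=-E/4$, or $\mu=0$ if $\Mor(A)<\infty$. We claim that
\begin{equation}\label{drop}
N(A+2EK,\mu)\le N(A,\mu)-m .
\end{equation}
Write $a_\mu=a-\mu\|\cdot\|^2$. This form is bounded below by $-E$, and it is
negative definite on $Z_*$. Let $\theta=\frac\pi2[\dist(\cdot,y)/r-3]$. By
\eqref{radius} we have $|\nabla\theta|^2\le E$, and both $\nabla\theta$ and
$\cos\theta$ vanish almost everywhere outside $B(y,4r)$. Lemma \ref{IMS}(i)
therefore gives
\begin{align*}
a_\mu(u)+2E\|Ku\|^2
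&\ge a_\mu(u\cos\theta)+a_\mu(u\sin\theta)+E\|Ku\|^2\\
&\ge a_\mu(u\sin\theta).
\end{align*}
Suppose that the left side is negative definite on a finite-dimensional space
$Y$. Then $u\mapsto u\sin\theta$ is injective on $Y$, and $a_\mu$ is negative
definite on its image $Y'$. The elements of $Y'$ vanish in $B(y,3r)$. By Lemma
\ref{IMS}(ii), $a_\mu$ is negative definite on $Y'\oplus Z_*$. Hence
$\dim Y+m\le N(A,\mu)$, which is \eqref{drop}.

By Lemma \ref{compress} there is a subspace $Z_\mu\subset\ran K$ with
\begin{equation}\label{outside}
\dim Z_\mu\le m,\qquad N(A+2EP_{Z_\mu},\mu)\le N(A,\mu)-m .
\end{equation}

{\em Step 3.} Let $Z=Z_*+Z_{-E/4}+Z_0$, where $Z_0$ is omitted if
$\Mor(A)=\infty$. Choose a basis $z_1,\dots,z_k$ of $Z$, with representatives
that vanish outside $B(y,4r)$; here $k\le3m$. Define
\[
\Pi(x):=\text{the orthogonal projection onto }
\operatorname{span}\{z_1(x),\dots,z_k(x)\}\subset\F^n .
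\]
The Gram--Schmidt process, carried out at each $x$, gives
\begin{equation}\label{frame}
\Pi(x)=\sum_{j=1}^ke_j(x)e_j(x)^*,
\end{equation}
where each $e_j$ is measurable and $|e_j(x)|\in\{0,1\}$. This proves (a).
Multiplication by $\Pi$ is an orthogonal projection in $L^2$ whose range
contains $Z$. Consequently it dominates $P_{Z_*}$ and each $P_{Z_\mu}$. Now (b)
follows from \eqref{inside}, and (c) and (d) follow from \eqref{outside}.
\end{proof}

\begin{remark}
Step 3 replaces an operator of finite rank by a potential of small pointwise
rank. This is what allows the lemma to be iterated: $A'$ is again local, whereas
$A+2EP_Z$ in general is not.
\end{remark}

\subsection{One scale}

Set
\[
\kappa:=3v(64D)^{d/2}.
\]

\begin{lemma}\label{scale}
Let $A$ be a local operator with $A\ge-E$ and $N(A,-E/4)<\infty$. There are an
integer $m$ with $0\le m\le N(A,-E/4)$, a matrix potential $U$, and a measurable
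field $P(x)$ of orthogonal projections, such that
\begin{equation}\label{onescale}
A+U\ge-\tfrac12E,\qquad0\le U(x)\le2DE\,P(x),\qquad
\int\tr P\,dx\le\kappa\,E^{-d/2}m .
\end{equation}
If $\Mor(A)<\infty$, then $\Mor(A+U)\le\Mor(A)-m$. Moreover, $U$ is a sum of at
most $3m$ terms of the type appearing in \eqref{bumps}, with $R_j=4r$.
\end{lemma}

\begin{proof}
Let $y_1,y_2,\dots$ be an $r$-net and put $A_0=A$. Given $A_{i-1}$, apply Lemma
\ref{ball} to $A_{i-1}$ and $y_i$. This yields $m_i$ and $\Pi_i$, and we put
$A_i=A_{i-1}+2E\,\Pi_i$. The operator $A_i$ is local and $A_i\ge A$, so the
process can be continued. By (c),
\[
m:=\sum_im_i\le N(A,-E/4).
\]
Thus only finitely many $m_i$ are nonzero, and $\Pi_i=0$ for all the other $i$.
Put $U=2E\sum_i\Pi_i$. The assertion about the Morse index follows from (d). The
description of $U$ follows from \eqref{frame} and the identity
$2E=128D(4r)^{-2}$.

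Since $A+U\ge A_i$ for every $i$, property (b) shows that the form of $A+U$ is
bounded below by $-E/4$ on functions that vanish outside any one ball
$B(y_i,2r)$. Lemma \ref{global} and \eqref{radius} give $A+U\ge-E/2$.

Let $P(x)$ be the projection onto the sum of the ranges of the $\Pi_i(x)$. At
each point at most $D$ of the $\Pi_i(x)$ are nonzero, so $U\le2DE\,P$. Finally,
(a) and (G2) give
\[
\int\tr P\,dx\le\sum_i\int\tr\Pi_i\,dx\le3m\,v(4r)^d=\kappa E^{-d/2}m .
\qedhere
\]
\end{proof}

\subsection{All scales. Proof of Theorem \ref{main}}

If $H\ge0$ we take $W=0$. Otherwise let $-E_0<0$ be the bottom of the spectrum
of $H$, and put $E_k=2^{-k}E_0$. Starting from $H^{(0)}=H$, we define local
operators $H^{(k)}\ge H$ with $H^{(k)}\ge-E_k$ as follows. Lemma \ref{scale},
applied to $H^{(k)}$ and $E_k$, provides $m_k$, $U_k$ and $P_k$, and we put
$H^{(k+1)}=H^{(k)}+U_k$. The lemma gives
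\begin{equation}\label{budget}
m_k\le N(H,-E_k/4),\qquad\sum_{k\ge0}m_k\le\Mor(H),
\end{equation}
the second inequality being trivial if $\Mor(H)=\infty$.

Define $W=\sum_{k\ge0}U_k$. The series converges uniformly, because
$\|U_k\|_\infty\le2DE_k$. We have $H+W\ge H^{(k)}\ge-E_k$ for all $k$, so
$H+W\ge0$. If $\Mor(H)<\infty$, then \eqref{bumps} follows from Lemma
\ref{scale} and \eqref{budget}.

It remains to estimate $W$. The projections $P_k(x)$ need not commute, so we
replace them by a nested family. Let $Q_k(x)$ be the projection onto
$\ran P_0(x)+\dots+\ran P_k(x)$, and let $Q_{-1}=0$. The differences
$Q_k-Q_{k-1}$ are mutually orthogonal projections, and
$\tr(Q_k-Q_{k-1})\le\tr P_k$. Using $P_k\le Q_k$ and $\sum_{k\ge j}E_k=2E_j$, we
find
\[
0\le W\le2D\sum_{k\ge0}E_kQ_k=4D\sum_{j\ge0}E_j\,(Q_j-Q_{j-1}).
\]
The eigenvalues of a self-adjoint matrix are monotone in the matrix. Hence, for
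every $p>0$ and at every point,
\[
\tr W^p\le(4D)^p\sum_{j\ge0}E_j^p\,\tr P_j .
\]
Taking $p=\gamma+d/2$ and integrating with the help of \eqref{onescale}, we
obtain
\begin{equation}\label{sum}
\int_\Omega\tr W^{\gamma+d/2}\,dx
\le\kappa\,(4D)^{\gamma+d/2}\sum_{j\ge0}E_j^\gamma\,m_j .
\end{equation}
For $\gamma=0$ the last sum is at most $\Mor(H)$, by \eqref{budget}. For
$\gamma>0$ we use the first inequality in \eqref{budget}. With $\lambda$ running
over the negative eigenvalues of $H$,
\[
\sum_{j\ge0}E_j^\gamma m_j\le\sum_\lambda\ \sum_{j:\,E_j<4|\lambda|}E_j^\gamma
\le\frac{4^\gamma}{1-2^{-\gamma}}\,\Tr H_-^\gamma .
\]
This proves \eqref{converse}, with
\[
C_0=\kappa(4D)^{d/2},\qquad
C_\gamma=\frac{\kappa\,(4D)^{\gamma+d/2}\,4^\gamma}{1-2^{-\gamma}}\quad(\gamma>0).
\]
\qed

\subsection{The opposite bound. Proof of Theorem \ref{twosided}}\label{upper}

We first give the sources for \eqref{LT} with a constant independent of $n$. For
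$\gamma\ge\frac12$ and all $d$ it is proved in \cite{HLW}. For $d\ge3$ and
$\gamma=0$ it is proved in \cite{Hun}. The case $d\ge3$, $\gamma>0$ follows by
applying that result to $(W-\tau)_+$ and integrating against
$\gamma\tau^{\gamma-1}d\tau$.

For $d=2$ and $\gamma>0$, the original argument of \cite{LT} applies to
matrices. Fix $1<s<1+\gamma$ and put $W_\tau=(W-\tau/2)_+$. The
Birman--Schwinger principle and the inequality
$\Tr(S^{1/2}TS^{1/2})^s\le\Tr(S^{s/2}T^sS^{s/2})$ for $S,T\ge0$ (see
\cite{Araki}) give
\[
N(-\Delta-W,-\tau)
\le\Tr\big(W_\tau^{1/2}(-\Delta+\tfrac\tau2)^{-1}W_\tau^{1/2}\big)^s
\le c_s\,\tau^{1-s}\int\tr W_\tau^s\,dx .
\]
Integration against $\gamma\tau^{\gamma-1}d\tau$ yields \eqref{LT}.

We turn to \eqref{both}. The second inequality is trivial if
$\Tr H_-^\gamma=\infty$, and otherwise it follows from Theorem \ref{main} with
$M=\R^d$. For the first, let $W\ge0$ satisfy $H+W\ge0$ and
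$\int\tr W^{\gamma+d/2}<\infty$, and extend $W$ by zero to $\R^d$. For
$u\in\dom q$,
\[
q(u)+\varepsilon\int|\nabla u|^2
\ge\varepsilon\int|\nabla u|^2-\int\langle Wu,u\rangle .
\]
The left side is the form of $H_\varepsilon$. By the min--max principle and
\eqref{LT},
\[
\Tr(H_\varepsilon)_-^\gamma
\le\varepsilon^\gamma\Tr(-\Delta-\varepsilon^{-1}W)_-^\gamma
\le L_{\gamma,d}\,\varepsilon^{-d/2}\int\tr W^{\gamma+d/2}\,dx .
\]
Taking the infimum over $W$ completes the proof. \qed

\section{Applications}\label{s4}

We give four examples. The first shows that the form of Theorem \ref{twosided}
cannot be improved. The others depend on the fact that stability, unlike the
Morse index, is a convex condition on the potential.

\medskip\noindent
{\bf Example 1 (The role of $\varepsilon$).} Let $n=1$ and $\Omega=(0,1)^d$, so
that the first Dirichlet eigenvalue is $\omega=d\pi^2$. Take the constant
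potential $V=-(1+2\varepsilon)\omega$. Then $H+2\varepsilon\omega\ge0$, while
$H_\varepsilon$ has the eigenvalue $-\varepsilon\omega$. Thus
\[
\cD_{\gamma+d/2}(H)\le(2\varepsilon\omega)^{\gamma+d/2},\qquad
\Tr H_-^\gamma\ge\Tr(H_\varepsilon)_-^\gamma\ge(\varepsilon\omega)^\gamma .
\]
Letting $\varepsilon\to0$, we see that $\varepsilon^{d/2}$ cannot be replaced by
a smaller power of $\varepsilon$ in \eqref{both}. We also see that no inequality
$\Tr H_-^\gamma\le C\,\cD_{\gamma+d/2}(H)$ is possible.

\medskip\noindent
{\bf Example 2 (A convex variational formula).} Let $H$ be as in
\eqref{problem}. For a matrix function $\sigma$ put
$\|\sigma\|_p=(\int\tr|\sigma|^p\,dx)^{1/p}$. Call a finite family
$u_1,\dots,u_k\in\dom q$ \emph{admissible} if its members are bounded and have
bounded support. The empty family is allowed, and no orthogonality is required.
The \emph{density} of the family is the matrix
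$\rho(x)=\sum_iu_i(x)u_i(x)^*$.

\begin{proposition}\label{dual}
If $1<p<\infty$ and $p'=p/(p-1)$, then
\[
\cD_p(H)^{1/p}=\sup\Big\{-\sum_iq(u_i):\ \{u_i\}\text{ admissible},\
\|\rho\|_{p'}\le1\Big\}.
\]
\end{proposition}

\begin{proof}
Denote the supremum by $S$. If $W\ge0$ and $H+W\ge0$, then
$-\sum_iq(u_i)\le\int\tr(W\rho)\le\|W\|_p\|\rho\|_{p'}$. Hence
$S\le\cD_p(H)^{1/p}$.

Suppose now that $S<\infty$. On the real space of self-adjoint matrix functions
$\sigma\in L^{p'}$, define
\[
F(\sigma)=\inf\Big\{\sum_iq(u_i)+S\,\|(\sigma+\rho)_+\|_{p'}\Big\},
\]
the infimum being over admissible families. The map
$\sigma\mapsto\|\sigma_+\|_{p'}$ is sublinear, since it is the supremum of
$\int\tr(W\sigma)$ over $W\ge0$ with $\|W\|_p\le1$. By homogeneity,
$\sum_iq(u_i)\ge-S\|\rho\|_{p'}$ for every admissible family. It follows that
\[
-S\|\sigma\|_{p'}\le F(\sigma)\le S\|\sigma_+\|_{p'} .
\]
Families can be joined and rescaled, so $F$ is sublinear. The Hahn--Banach
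theorem gives a self-adjoint $W\in L^p$ with $\int\tr(W\sigma)\le F(\sigma)$ for
all $\sigma$. The upper bound on $F$ shows that $W\ge0$ and $\|W\|_p\le S$.

Taking $\sigma=-uu^*$, we get $q(u)+\int\langle Wu,u\rangle\ge0$ for bounded
$u\in\dom q$ of bounded support. A general $u\in\dom q$ is the limit in the form
norm of the functions $u_k=[2-|x|/k]\min\{1,k/|u|\}\,u$, and
$\langle Wu_k,u_k\rangle\le\langle Wu,u\rangle$. Thus $H+W\ge0$.
\end{proof}

For $d\ge3$, Theorem \ref{twosided} can now be written without reference to $W$:
\[
L_{0,d}^{-1}\,\varepsilon^{d/2}\Mor(H_\varepsilon)
\le\sup_{\{u_i\}}
\frac{\big(-\sum_iq(u_i)\big)_+^{d/2}}
{\big(\int\tr\rho^{\,d/(d-2)}\,dx\big)^{(d-2)/2}}
\le C_0\Mor(H),
\]
where the supremum is over admissible families with $\rho\ne0$. Any such family
gives a lower bound for the Morse index, and by Example 1 only the change from
$H$ to $H_\varepsilon$ prevents this bound from always being sharp up to a
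constant.

\medskip\noindent
{\bf Example 3 (Comparison with averaged potentials).} Let $K_1,\dots,K_l$ be
constant $n\times m$ matrices and $b>0$ a number such that
\[
\sum_\alpha K_\alpha^*K_\alpha=I_m,\qquad\sum_\alpha K_\alpha K_\alpha^*\le bI_n .
\]
For an $n\times n$ matrix $T$ put $\Phi(T)=\sum_\alpha K_\alpha^*TK_\alpha$.

\begin{proposition}\label{average}
Let $H$ be as in \eqref{problem} with $V$ bounded, and let $\gamma$ satisfy
\eqref{range}. Then, with Dirichlet conditions on $\Omega$,
\[
\Tr\big(-(1+\varepsilon)\Delta+\Phi(V)\big)_-^\gamma
\le L_{\gamma,d}\,C_\gamma\,b\,\varepsilon^{-d/2}\,\Tr H_-^\gamma .
\]
\end{proposition}

\begin{proof}
We may assume that the right side is finite. Let $W$ be given by Theorem
\ref{main}. For $u\in H_0^1(\Omega;\F^m)$ we have
$\sum_\alpha|\nabla K_\alpha u|^2=|\nabla u|^2$. Testing $H+W\ge0$ on each
$K_\alpha u$ and summing gives $-\Delta+\Phi(V)+\Phi(W)\ge0$.

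Let $p=\gamma+d/2\ge1$. For a unit vector $e$, the number
$\langle\Phi(W)e,e\rangle$ is a convex combination of the eigenvalues of $W$, so
$\langle\Phi(W)e,e\rangle^p\le\langle\Phi(W^p)e,e\rangle$. Summing over an
orthonormal eigenbasis of $\Phi(W)$ gives
\[
\tr\Phi(W)^p\le\tr\Phi(W^p)\le b\,\tr W^p .
\]
Hence $\cD_p(-\Delta+\Phi(V))\le b\,C_\gamma\Tr H_-^\gamma$, and the first
inequality in \eqref{both} finishes the proof.
\end{proof}

Let $f_1,\dots,f_n$ be the standard basis of $\F^n$. The choices
$K_\alpha=f_\alpha f_\alpha^*$ (with $b=1$) and $K_\alpha=n^{-1/2}f_\alpha$
(with $b=1/n$) give, for $d\ge3$,
\begin{align}
\sum_{\alpha=1}^n\Mor\big(-(1+\varepsilon)\Delta+V_{\alpha\alpha}\big)
&\le L_{0,d}\,C_0\,\varepsilon^{-d/2}\Mor(H),\notag\\
n\,\Mor\big(-(1+\varepsilon)\Delta+\tfrac1n\tr V\big)
&\le L_{0,d}\,C_0\,\varepsilon^{-d/2}\Mor(H).\label{tracebound}
\end{align}
So no coupling between the components can remove more than a fixed proportion of
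the unstable modes of the uncoupled equations with diffusion coefficient
$1+\varepsilon$, however many components there are. The restriction on the
dimension matters. For $V=-tf_1f_1^*$ on $(0,1)$ and $t\to\infty$, the left side
of \eqref{tracebound} is asymptotic to $\pi^{-1}\sqrt{nt/(1+\varepsilon)}$,
whereas $\Mor(H)$ is asymptotic to $\pi^{-1}\sqrt t$.

\medskip\noindent
{\bf Example 4 (Conformal bounds for systems).} For $n=1$ the next result is the
theorem of \cite{GNS}, which includes the bounds of \cite{Kor,GNY}. The use of a
branched covering in its second part goes back to Yang and Yau \cite{YY}.

\begin{proposition}\label{conformal}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$, and
let $V$ be a bounded self-adjoint $n\times n$ matrix potential. Then
\begin{equation}\label{korevaar}
\Mor(-\Delta_g+V)\ge c\,\vol(M,g)^{1-d/2}\,
\tr\Big(\int_MV\,dv_g\Big)_-^{d/2},
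\end{equation}
where $c>0$ depends only on the conformal class of $g$, and not on $n$. If $M$
is an orientable surface of genus $h$, one can take $c=c_0/(h+1)$ with an
absolute constant $c_0>0$.
\end{proposition}

\begin{proof}
Write $N=\Mor(-\Delta_g+V)$, $T=\int_MV\,dv_g$ and
$q_g(u)=\int_M(|\nabla u|_g^2+\langle Vu,u\rangle)\,dv_g$. Fix a metric $g_0$ in
the conformal class. If $d\ge3$ write $g=\varphi^{4/(d-2)}g_0$ with $\varphi>0$,
and if $d=2$ put $\varphi=1$. In both cases
$|\nabla u|_g^2\,dv_g=\varphi^2|\nabla u|_{g_0}^2\,dv_{g_0}$. Therefore
$w\mapsto q_g(w/\varphi)$ is a local form on $(M,g_0)$, of Morse index $N$.
Theorem \ref{main} gives $W\ge0$ with $\int\tr W^{d/2}dv_{g_0}\le C_0N$ and
\[
q_g(u)+\int_M\langle Wu,u\rangle\varphi^2\,dv_{g_0}\ge0,\qquad u\in H^1(M;\F^n).
\]
Constant vectors $u$ show that $-T\le\int W\varphi^2\,dv_{g_0}$. Monotonicity of
eigenvalues, the triangle inequality for the Schatten norm of exponent $d/2$,
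and H\"older's inequality now give
\[
\tr T_-^{d/2}\le\Big(\int_M(\tr W^{d/2})^{2/d}\varphi^2\,dv_{g_0}\Big)^{d/2}
\le C_0N\vol(M,g)^{d/2-1}.
\]
This is \eqref{korevaar}.

Now let $M$ be an orientable surface of genus $h$. By the Riemann--Roch theorem
there is a nonconstant holomorphic map $\psi:M\to S^2$ of degree
$\delta\le h+1$. Let $\nu$ be the pullback of the area measure of the round
sphere. Labeling the sheets over the complement of a null set identifies
$L^2(M,\nu;\F^n)$ with $L^2(S^2;\F^{n\delta})$. The density of $\nu$ is bounded
and positive almost everywhere, so Rellich's theorem gives, for every $\eta>0$,
\[
\int|u|^2\,dv_g\le\eta\int|\nabla u|_g^2\,dv_g+C(\eta)\int|u|^2\,d\nu .
\]
Thus $q_g$, with domain $H^1(M;\F^n)$, is closed and bounded from below in
$L^2(M,\nu;\F^n)$. It is a local form over $S^2$, because
$|\nabla(\chi\circ\psi)|_g^2\,dv_g=(|\nabla\chi|^2\circ\psi)\,d\nu$. Theorem
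\ref{main} provides an $n\delta\times n\delta$ stabilizer $W$ on $S^2$ with
$\int\tr W\le C_0N$, where $C_0$ is now an absolute constant.

Let $u_1,\dots,u_k\in\F^n$ be orthonormal eigenvectors for the negative
eigenvalues of $T$. Regarded as constant functions on $M$, they correspond to
the vectors $\hat u_i=(u_i,\dots,u_i)\in\F^{n\delta}$, which are orthogonal and
satisfy $|\hat u_i|^2=\delta$. Hence
\[
\tr T_-=-\sum_iq_g(u_i)\le\int_{S^2}\sum_i\langle W\hat u_i,\hat u_i\rangle
\le\delta\int_{S^2}\tr W\le(h+1)\,C_0N .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Araki} H.~Araki, On an inequality of Lieb and Thirring,
\emph{Lett. Math. Phys.} \textbf{19} (1990), 167--170.

\bibitem{Arnold} V.~I.~Arnol'd, The Sturm theorems and symplectic geometry,
\emph{Funct. Anal. Appl.} \textbf{19} (1985), 251--259.

\bibitem{BFS} S.~Bachmann, R.~Froese and S.~Schraven, Two-sided Lieb--Thirring
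bounds, arXiv:2403.19023.

\bibitem{CJLS} G.~Cox, C.~K.~R.~T.~Jones, Y.~Latushkin and A.~Sukhtayev, The
Morse and Maslov indices for multidimensional Schr\"odinger operators with
matrix-valued potentials, \emph{Trans. Amer. Math. Soc.} \textbf{368} (2016),
8145--8207.

\bibitem{CFKS} H.~L.~Cycon, R.~G.~Froese, W.~Kirsch and B.~Simon,
\emph{Schr\"odinger Operators, with Application to Quantum Mechanics and Global
Geometry}, Springer, 1987.

\bibitem{DR} D.~Damanik and C.~Remling, Schr\"odinger operators with many bound
states, \emph{Duke Math. J.} \textbf{136} (2007), 51--80.

\bibitem{DFM} G.~David, M.~Filoche and S.~Mayboroda, The landscape law for the
integrated density of states, \emph{Adv. Math.} \textbf{390} (2021), 107946.

\bibitem{DJ} J.~Deng and C.~Jones, Multi-dimensional Morse index theorems and a
symplectic view of elliptic boundary value problems, \emph{Trans. Amer. Math.
Soc.} \textbf{363} (2011), 1487--1508.

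\bibitem{Fef} C.~Fefferman, The uncertainty principle, \emph{Bull. Amer. Math.
Soc.} \textbf{9} (1983), 129--206.

\bibitem{GNS} A.~Grigor'yan, N.~Nadirashvili and Y.~Sire, A lower bound for the
number of negative eigenvalues of Schr\"odinger operators, \emph{J. Differential
Geom.} \textbf{102} (2016), 395--408.

\bibitem{GNY} A.~Grigor'yan, Y.~Netrusov and S.-T.~Yau, Eigenvalues of elliptic
operators and geometric applications, \emph{Surveys in Differential Geometry}
\textbf{IX} (2004), 147--218.

\bibitem{HS} P.~Howard and A.~Sukhtayev, The Maslov and Morse indices for
Schr\"odinger operators on $[0,1]$, \emph{J. Differential Equations}
\textbf{260} (2016), 4499--4549.

\bibitem{Hun} D.~Hundertmark, On the number of bound states for Schr\"odinger
operators with operator-valued potentials, \emph{Ark. Mat.} \textbf{40} (2002),
73--87.

\bibitem{HLW} D.~Hundertmark, A.~Laptev and T.~Weidl, New bounds on the
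Lieb--Thirring constants, \emph{Invent. Math.} \textbf{140} (2000), 693--704.

\bibitem{KS} R.~Kerman and E.~Sawyer, The trace inequality and eigenvalue
estimates for Schr\"odinger operators, \emph{Ann. Inst. Fourier} \textbf{36}
(1986), 207--228.

\bibitem{KMS} R.~Killip, S.~Molchanov and O.~Safronov, A relation between the
positive and negative spectra of elliptic operators, \emph{Lett. Math. Phys.}
\textbf{107} (2017), 1799--1807.

\bibitem{Kor} N.~Korevaar, Upper bounds for eigenvalues of conformal metrics,
\emph{J. Differential Geom.} \textbf{37} (1993), 73--93.

\bibitem{LT} E.~H.~Lieb and W.~Thirring, Inequalities for the moments of the
eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev
inequalities, in \emph{Studies in Mathematical Physics}, Princeton Univ. Press,
1976, 269--303.

\bibitem{Saf} O.~Safronov, Lower bounds on the eigenvalue sums of the
Schr\"odinger operator and the spectral conservation law, arXiv:1002.0080.

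\bibitem{Weder} R.~Weder, Reverse Lieb--Thirring inequality for the half-line
matrix Schr\"odinger operator, arXiv:2405.00799.

\bibitem{YY} P.~Yang and S.-T.~Yau, Eigenvalues of the Laplacian of compact
Riemann surfaces and minimal submanifolds, \emph{Ann. Scuola Norm. Sup. Pisa}
\textbf{7} (1980), 55--63.

\end{thebibliography}

\end{document}
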